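\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Rub}{\mathsf{S}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\oL}{\overline{L}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{The real Gromov-Witten/Pairs correspondence for $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define invariants by integration over the real loci of the moduli
spaces of stable pairs on $\PP^3$. We prove they are equivalent, in all
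genera and degrees, to the real Gromov-Witten invariants of Georgieva and
Zinger. The correspondence holds equivariantly and with descendents.
In the proof, both theories are cut along a quadric surface. The real
structure then becomes a relative condition: the class of the real
Hilbert scheme of points of the quadric.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Real stable pairs}
Let $X=\PP^3$ carry the standard real structure, written as
$$\sigma[z_1,z_2,z_3,z_4]=[\bar z_2,\bar z_1,\bar z_4,\bar z_3]\ .$$
Let $P_n(X,d)$ be the moduli space of stable pairs \cite{PT}
$$I=[\OO_X\rightarrow F]\ ,\qquad \chi(F)=n\ ,\qquad \deg F=d\ .$$
The space $P_n(X,d)$ is defined over $\R$ and has virtual dimension $4d$.
Denote the real locus by $P_n^\R(X,d)$. In Section \ref{virt}, we orient
the real obstruction theory and obtain a virtual class
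$$[P_n^\R(X,d)]^{vir}\in H_{4d}\big(P_n^\R(X,d),\mathbb{Z}\big)\ .$$

Let $\mathbb{F}$ be the universal sheaf. A point $\pt\in X$ determines
descendents
$$\tau_k(\pt)=\mathrm{ch}_{k+2}(\mathbb{F})|_{\pt\times P_n(X,d)}
\in H^{2k+4}(P_n(X,d),\Q)\ .$$
For a monomial $\tau$ in the descendents, the real partition function is
$$\ZZ^\R_{P,d}(\tau)=\sum_n q^n\int_{[P_n^\R(X,d)]^{vir}}\tau\ .$$
A real curve through $\pt$ also contains $\sigma\pt$. The insertion
$\tau_0(\pt)^d$ therefore counts real pairs through $d$ conjugate pairs
of points.

\subsection{Real stable maps}\label{rsm}
Georgieva and Zinger \cite{GZ1,GZ2} have oriented the moduli spaces of
real stable maps to $X$ in every genus. Let
$\langle\tau\rangle^\R_{g,d}$ be their invariant for connected domains
with conjugate pairs of markings. Each factor $\tau_k(\pt)$ of $\tau$ is
inserted at the first point of a pair. The line through a conjugate
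pair of points is counted with sign $+1$. In genus 0, the invariants
$\langle\tau_0(\pt)^d\rangle^\R_{0,d}$ agree up to sign with the
Welschinger counts \cite{W}.

A disconnected real curve may also have pairs of conjugate connected
components. Such pairs are governed by the complex invariants
$\langle\,\cdot\,\rangle_{g,d/2}$ of $X$. Let $\tau^\sharp$ be obtained
from $\tau$ by the substitution
$$\tau_k(\pt)\mapsto \tau_k(\pt)+(-1)^k\tau_k(\sigma\pt)\ ,$$
and let
\begin{equation}\label{free}
\mathsf{F}_d(\tau)=\sum_{g\geq0}u^{g-1}\langle\tau\rangle^\R_{g,d}
+\frac12\sum_{g\geq 0}(-1)^{g-1}u^{2g-2}\langle\tau^\sharp\rangle_{g,d/2}\ .
\end{equation}
The second sum is omitted for odd $d$. The real partition functions are
defined by
$$\sum_{d\geq0}y^d\,\ZZ^\R_{GW,d}(e^{\mathbf t})
=\exp\Big(\sum_{d>0}y^d\,\mathsf{F}_d(e^{\mathbf t})\Big)\ ,$$
where $\mathbf t$ is a formal linear combination of descendents.

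\subsection{Correspondence}
The complex Gromov-Witten and sheaf counting theories of a 3-fold are
related by the MNOP correspondence \cite{MNOP1,MNOP2,PT}.
Our main result is a real correspondence for $\PP^3$.

\begin{Theorem}\label{main}
For all $d$, the series $\ZZ^\R_{P,d}(\tau_0(\pt)^d)$ is the Laurent
expansion of a rational function in $q$, and
$$q^{-2d}\,\ZZ^\R_{P,d}\big(\tau_0(\pt)^d\big)
=u^{2d}\,\ZZ^\R_{GW,d}\big(\tau_0(\pt)^d\big)$$
after the variable change $-q=e^{u/2}$.
\end{Theorem}

For $d=1$, the two sides are $q^{-2}(q-q^3)$ and $2\sinh(u/2)$.
The complex invariants in \eqref{free} are determined by complex stable
pairs \cite{MOOP,MPT}. Hence, Theorem \ref{main} expresses every invariant
$\langle\tau_0(\pt)^d\rangle^\R_{g,d}$ in terms of sheaf counts.

\subsection{Descendents}\label{desc}
The compact torus $\T=S^1\times S^1$ acts diagonally on $X$ and commutes
with $\sigma$. The hyperplane class restricts to
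$$(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=(a,-a,b,-b)$$
at the coordinate points $\pt_1,\pt_2,\pt_3,\pt_4$. The tangent weights
at $\pt_i$ are $\lambda_i-\lambda_j$ for $j\neq i$. Both real theories
lift to $\T$-equivariant theories with values in $\Q[a,b]$.
From now on, all invariants are equivariant.

For a partition $\alpha$, let
$\tau_\alpha(\pt)=\prod_j\tau_{\alpha_j-1}(\pt)$. Since $\sigma$
exchanges $\pt_1$ with $\pt_2$ and $\pt_3$ with $\pt_4$, we consider the
insertions
$$\tau=\tau_\alpha(\pt_1)\,\tau_{\alpha'}(\pt_3)\ .$$

\begin{Theorem}\label{rat}
The series $\ZZ^\R_{P,d}(\tau)$ is the Laurent expansion in $q$ of an
element of $\Q(q,a,b)$.
\end{Theorem}

We reserve the letters $Q$ and $v$ for the Euler characteristic and genus
variables of the complex theories. Pandharipande and Pixton \cite{PP2}
have constructed a universal matrix
$$\mathsf{K}_{\alpha,\widehat\alpha}\in\Q[i,w_1,w_2,w_3]((v))$$
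which governs the complex descendent correspondence for toric 3-folds.
Let $\widehat\tau$ be obtained from $\tau$ by the substitutions
$$\tau_\alpha(\pt_j)\mapsto\sum_{\widehat\alpha}
\mathsf{K}_{\alpha,\widehat\alpha}\ \tau_{\widehat\alpha}(\pt_j)\ ,$$
where $w_1,w_2,w_3$ are the tangent weights at $\pt_j$. If only $\tau_0$
occurs, then $\widehat\tau=\tau$. The same matrix governs the real theory.

\begin{Theorem}\label{cor}
After the variable changes $-q=e^{u/2}$ and $v=-iu$,
$$q^{-2d}\,\ZZ^\R_{P,d}(\tau)=u^{2d}\,\ZZ^\R_{GW,d}(\widehat\tau)\ .$$
\end{Theorem}

Theorem \ref{main} is the case $\tau=\tau_0(\pt_1)^d$ of Theorems
\ref{rat} and \ref{cor}.

\subsection{Past work}
The complex correspondence for toric 3-folds was proven in
\cite{MOOP,MPT} for primary fields and in \cite{PP2} for descendents.
We use these results together with the rationality of the capped
descendent vertex \cite{PP1}. The real Gromov-Witten invariants of $\PP^3$
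were expressed as graph sums in \cite{GZ2} and studied further by Niu and
Zinger \cite{NZ}. The graph sum is our only input from real
Gromov-Witten theory.

Sums over self-conjugate partitions occur in the real topological vertex
of Krefl, Pasquetti, and Walcher \cite{KPW} and in the real theory of
local curves of Georgieva and Ionel \cite{GI}. On the sheaf side, Levine
\cite{L} has developed virtual localization with values in Witt rings.
Quadratic Donaldson-Thomas invariants of Hilbert schemes of points were
computed by Viergever \cite{Vi} and by Levine and Viergever \cite{LV}.
To our knowledge, no correspondence between real stable maps and real
sheaves was previously known for a compact 3-fold. We do not treat
incidence conditions at real points.

\subsection{Plan of the paper}
The real virtual class is constructed in Section \ref{virt}. In Section
\ref{rel}, we introduce the blow-up $Y$ of $X$ along a line and calculate
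the class $\Xi$ of the real Hilbert schemes of the exceptional quadric
$D$. In Section \ref{loc}, both real theories are written in terms of the
complex geometry $Y/D$ with relative condition $\Xi$. The stable pairs
formula contains one unknown sign for each intersection number with $D$.
The two formulas are matched in Section \ref{cap} by capped localization.
The unknown signs are determined in Section \ref{signs} by a dimension
constraint.

\section{The real virtual class}\label{virt}

\subsection{Charts}\label{charts}
The space $P=P_n(X,d)$ is the truncation of a quasi-smooth derived scheme
over $\R$ with tangent complex $\RHom(I,I)_0[1]$, see \cite{STV}. A high
power of an ample determinant line bundle embeds the derived scheme
$\T$-equivariantly in a nonsingular real variety $A$. Let $V$ be the
normal bundle of the embedding.

Locally on $A$, the derived scheme is the zero locus of a section of a
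vector bundle. Near $P$, any two such sections differ by a bundle
isomorphism which induces the identity of $V$. We patch the local sections
by a partition of unity and average over $\T$ and $\sigma$. The result is
a \emph{chart} $(\mathcal A,\mathcal V,\mathsf s)$ consisting of
\begin{enumerate}
\item[(i)] a neighborhood $\mathcal A$ of $P(\C)$ in $A(\C)$,
\item[(ii)] a $C^\infty$ complex vector bundle $\mathcal V$ on
$\mathcal A$ extending $V$,
\item[(iii)] a section $\mathsf s$ of $\mathcal V$ with zero set $P(\C)$.
\end{enumerate}
The localized Euler class of $\mathsf s$ is the usual virtual class, since
the rescaled graphs of $\mathsf s$ converge to the normal cone \cite{S}.

The $\sigma$-fixed part $(\mathcal A^\sigma,\mathcal V^\sigma,\mathsf s)$
has the compact zero set $P^\R$. Given an orientation of the virtual bundle
$T\mathcal A^\sigma-\mathcal V^\sigma$, the localized equivariant Euler
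class defines $[P^\R]^{vir}$. Two choices of patching are joined by linear
interpolation near $P$. Two embeddings are compared in their product,
which changes a chart only by stabilization. The class is therefore
independent of the chart. The virtual localization formula holds by
ordinary localization on $\mathcal A^\sigma$.

\subsection{Orientation}
For a real stable pair, $\RHom(I,I)=\RHom(I,I)_0\oplus\R$. We must
therefore orient the determinant of $\RHom(I,I)$. We will orient
$\RHom(I,I)$ for every real perfect complex $I$ which has the numerical
class of a pair with invariants $(n,d)\in\mathbb{Z}^2$.

Let $L$ be the line through $\pt_1$ and $\pt_3$. The conjugate line $\oL$
through $\pt_2$ and $\pt_4$ is disjoint from $L$. For a coherent sheaf $E$
supported on $L$, let $E_\R=E\oplus\overline E$ be the associated real
sheaf. We have
$$\RHom\big(I\oplus E_\R[-1],I\oplus E_\R[-1]\big)
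=\RHom(I,I)\oplus B(I,E)$$
over $\R$, where
$$B(I,E)=\RHom_\C(I,E[-1])\oplus\RHom_\C(E[-1],I)\oplus\RHom_\C(E,E)\ .$$
The complex $B(I,E)$ is oriented by its complex structure. As in gauge
theory \cite{JTU}, we normalize orientations by their behavior under
direct sums.

\begin{Proposition}\label{orient}
There are orientations $\omega(I)$ of $\RHom(I,I)$, continuous in
families, which satisfy
\begin{equation}\label{sum}
\omega\big(I\oplus E_\R[-1]\big)=(-1)^{\chi(E)}\,\omega(I)\ .
\end{equation}
\end{Proposition}

\begin{proof}
Beilinson's resolution of the diagonal yields a functorial filtration of
$I$ with graded pieces
$$M_j\otimes\OO(-j)\ ,\qquad M_j=R\Gamma(I\otimes\Omega^j(j))[j]\ ,
\qquad 0\leq j\leq3\ .$$
Hence $\RHom(I,I)$ has a functorial filtration with graded pieces
$$M_j^\vee\otimes M_k\otimes H^0(\OO(j-k))\ ,\qquad j\geq k\ .$$
For $j=k$, the determinant is canonically trivial. For $j>k$, the
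dimension of $H^0(\OO(j-k))$ is $4$, $10$, or $20$, so the determinant is
a square. After fixing bases of these three spaces, we obtain orientations
$\omega_0(I)$ which are continuous in families.

Define the sign $\epsilon(I,E)$ by
$$\omega_0(I\oplus E_\R[-1])=\epsilon(I,E)\,(-1)^{\chi(E)}\,\omega_0(I)\ .$$
The comparison of the two orientations takes place on the graded pieces.
It involves only the real complexes $M_j(I)$ and the complex ones
$M_j(E)$. It makes sense for arbitrary such complexes and is locally
constant in families. Perfect complexes of vector spaces of equal rank are
connected by families. So $\epsilon$ depends only on the numerical classes
$c$ of $I$ and $c'$ of $I\oplus E_\R[-1]$.

Order the classes lexicographically by $(d,n)$. The sign $\epsilon(c,c')$
is defined whenever $c\leq c'$ and $c\equiv c'$ mod 2. We have
$$B(I,E_1\oplus E_2)=B(I,E_1)\oplus B\big(I\oplus (E_1)_\R[-1],E_2\big)$$
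compatibly with the complex structures, since $L$ and $\oL$ are disjoint.
Hence $\epsilon(c,c'')=\epsilon(c,c')\epsilon(c',c'')$. Each parity class
is totally ordered, so $\epsilon(c,c')=f(c)f(c')$ for signs $f(c)$. We
take $\omega=f\omega_0$.
\end{proof}

The function $f$ is unique up to one sign for each parity of $(n,d)$. For
$n\equiv d$ mod 2, we fix the signs by
\begin{equation}\label{norm}
\int_{[P^\R_0(X,0)]^{vir}}1=1\ ,\qquad
\int_{[P^\R_1(X,1)]^{vir}}\tau_0(\pt)=1\ .
\end{equation}
The two spaces here are a point and the Grassmannian of real lines. For
$n\not\equiv d$ mod 2, we will see there are no real $\T$-fixed pairs, so
the invariants vanish.

\section{Relative geometry}\label{rel}

\subsection{The quadric}
Let $\C^*$ act on $X$ by scaling $z_2$ and $z_4$. The unit circle acts
through $\T$, and the fixed locus is $L\sqcup\oL$. Let
$$U=X\setminus\oL\ ,\qquad \overline U=X\setminus L\ ,\qquad
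X^\circ=U\cap\overline U\ .$$
The action on $X^\circ$ is free with quotient
$$\pi:X^\circ\rightarrow D=L\times\oL\ .$$
Let $Y$ be the blow-up of $X$ along $\oL$. The exceptional divisor is $D$,
and $Y\setminus D=U$.

The quadric $D$ inherits a real structure $\sigma$. The real locus is a
sphere $R$, which we orient by the projection $R\cong L$. Let
$\Gamma\subset D\times D$ be the graph of $\sigma$, oriented as $D$.

For $i\in\{1,3\}$ and $j\in\{2,4\}$, let $x_{ij}=(\pt_i,\pt_j)\in D$. Let
$F_{ij}\subset Y$ be the invariant line from $\pt_i$ to $x_{ij}$. Write
$$s=a-b\ ,\qquad z=a+b\ .$$
The tangent weights $t_1,t_2$ of $D$ at $x_{ij}$ and the tangent weight
$w$ of $F_{ij}$ at $\pt_i$ are
$$\begin{array}{c|cccc}
 & x_{12} & x_{34} & x_{14} & x_{32}\\ \hline
(t_1,t_2) & (s,-s) & (-s,s) & (s,s) & (-s,-s)\\
w & 2a & 2b & z & z
\end{array}$$
The points $x_{12}$ and $x_{34}$ are real, while $x_{14}$ and $x_{32}$ are
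conjugate. In terms of the localized classes $1_x=[x]/e(T_xD)$,
\begin{equation}\label{RG}
[R]=-s\,1_{x_{12}}+s\,1_{x_{34}}\ ,\qquad
[\Gamma]=\sum_x e(T_xD)\ 1_x\otimes1_{\sigma x}\ .
\end{equation}

\subsection{Fock space}
The Fock space
$$\cF=\bigoplus_{m\geq0}H^*_\T(\Hilb^m(D))\otimes\Q(a,b)$$
is the polynomial algebra on the Nakajima classes $\qq_n(\gamma)$, see
\cite{N}. The Poincar\'e pairing is the Wick pairing determined by
\begin{equation}\label{pair}
\langle\qq_n(\gamma),\qq_n(\gamma')\rangle
=(-1)^{n-1}\,n\int_D\gamma\,\gamma'\ .
\end{equation}
Let $\qq_n\qq_n(\Gamma)$ be obtained by applying $\qq_n$ to both K\"unneth
factors of $[\Gamma]$. The basic vector of the paper is
$$\Xi=\exp\Big(\sum_{n\ \mathrm{odd}}\frac{\qq_n(R)}{n}
+\sum_{n\geq1}\frac{\qq_n\qq_n(\Gamma)}{2n}\Big)\ .$$

By localization, $\cF=\bigotimes_x\cF_x$. By \eqref{RG}, $\Xi$ is a
product of three factors. The factor in $\cF_{x_{14}}\otimes\cF_{x_{32}}$
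is
\begin{equation}\label{cfac}
\exp\Big(\sum_{n\geq1}\frac{s^2}{n}\ \qq_n(1_{x_{14}})\,
\qq_n(1_{x_{32}})\Big)\ .
\end{equation}
At a real fixed point $x$, let $t=e(T_xR)=\pm s$ and
$$p_n=\qq_n([x])/t\ .$$
We view the $p_n$ as power sums. Since $t_1+t_2=0$, the class of the
monomial ideal of shape $\nu$ is a multiple of the Schur function
$\mathsf{s}_\nu$, see \cite{V}. The factor of $\Xi$ in $\cF_x$ is
\begin{equation}\label{little}
\exp\Big(\sum_{n\ \mathrm{odd}}\frac{p_n}{n}
-\sum_{n\geq1}\frac{p_n^2}{2n}\Big)
=\sum_{\nu=\nu'}(-1)^{(|\nu|-r(\nu))/2}\,\mathsf{s}_\nu\ .
\end{equation}
The sum is over self-conjugate partitions, and $r(\nu)$ is the number of
diagonal boxes. The equality is Littlewood's identity
\cite[I.5, Example 9]{M}.

\subsection{The real Hilbert scheme}
The real locus $\Hilb^m_\R$ of $\Hilb^m(D)$ is a compact manifold of
dimension $2m$. The reduced subschemes form a dense open set with one
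component for each number of conjugate pairs. Consecutive components meet
where two points collide. Hence $\Hilb^m_\R$ is connected.

Choose a real conic in $D$ without real points. Let $\Omega$ be a real
rational 2-form on $D$ which has a double pole along the conic and is
positive on $R$. The top power of the induced form on $\Hilb^m(D)$ has
even divisor, and so orients $\Hilb^m_\R$. The orientation is
multiplicative for disjoint clusters of points. A real point carries the
orientation of $R$. A conjugate pair of clusters carries the complex
orientation of either cluster.

\begin{Proposition}\label{hilb}
We have $\ \sum_{m\geq0}[\Hilb^m_\R]=\Xi\,$.
\end{Proposition}

\begin{proof}
Let $\xi$ be the left side. For $\mu=(\mu_1,\ldots,\mu_\ell)$ of size $m$,
let
$$Z_\mu\subset D^\ell\times\Hilb^m(D)$$
be the closure of the locus where the points $y_j\in D$ are distinct and
the subscheme has cycle $\sum\mu_jy_j$. The correspondence $Z_\mu$ has
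complex dimension $m+\ell$ and defines the monomials
$\prod\qq_{\mu_j}(\gamma_j)$. The transpose sends $\xi$ to a class
$\xi^\mu$ on $D^\ell$ of real dimension $2\ell$.

The class $\xi^\mu$ is supported where the cycle $\sum\mu_jy_j$ is real.
This locus also has dimension $2\ell$. Its top-dimensional pieces are
indexed by the involutions $\iota$ of $\{1,\ldots,\ell\}$ which preserve
$\mu$. The piece of $\iota$ is a product with a factor $R$ for each fixed
index and a factor $\Gamma$ for each transposition. Points collide in
codimension at least 2, so each piece has a single multiplicity. The
multiplicity is a local intersection number and factors over the orbits of
$\iota$.

A fixed index with $\mu_j=n$ contributes a number $(-1)^{n-1}c_n$ which
depends only on $n$, and $c_1=1$. For a transposition, the real Hilbert
scheme is locally the graph of $\sigma$ on $\Hilb^n(D)$. Since $Z_{(n)}$
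has complex dimension $n+1$,
$$\sigma^*\qq_n(\gamma)=(-1)^{n-1}\qq_n(\sigma^*\gamma)\ .$$
By \eqref{pair}, a transposition contributes $n$. The resulting formulas
for all the classes $\xi^\mu$ are equivalent, by Wick's rule, to
$$\xi=\exp\Big(\sum_{n\geq1}c_n\frac{\qq_n(R)}{n}
+\sum_{n\geq1}\frac{\qq_n\qq_n(\Gamma)}{2n}\Big)\ .$$

Conjugation exchanges the two eigencoordinates at $x_{12}$, so the real
fixed ideals there have self-conjugate shape. By localization on
$\Hilb_\R^m$, the factor of $\xi$ in $\cF_{x_{12}}$ lies in the span of
the self-conjugate Schur functions. The same holds for $\Xi$ by
\eqref{little}. If the two factors differ, then the lowest term of the
difference is a nonzero multiple of $p_n$ for some $n\geq2$. But $p_n$
contains $\mathsf{s}_{(n)}$, and $(n)$ is not self-conjugate.
\end{proof}

\subsection{Unexpanded contributions}
Consider the complex relative theories of $Y/D$ in the class
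$$\beta=e[L]+m[F_{12}]\ ,\qquad \beta\cdot D=m\ ,\qquad
d_\beta=\int_\beta c_1(Y)=4e+3m\ .$$
In both theories, the $\C^*$-fixed objects for which the target is not
expanded along $D$ form a compact open subset of the fixed locus.
For $\eta\in\cF$, let
$$\ZZ^\circ_P(e,m;\tau\,|\,\eta)\ ,\qquad
\ZZ^\circ_{GW}(e,m;\tau\,|\,\eta)$$
be the contributions of these subsets to the localization formula
\cite{GP}. Only the part of $\eta$ of size $m$ is used.

A stable pair on $Y$ is weighted by $Q^{\chi}$, and $\eta$ is pulled back
from $\Hilb^m(D)$. The domain of a stable map may be disconnected, but no
connected component is contracted. A domain of arithmetic genus $h$ is
weighted by $v^{2h-2}$. For $\eta=\prod_j\qq_{\mu_j}(\gamma_j)$, we label
the relative points, impose the contact orders $\mu_j$, and insert
\begin{equation}\label{dict}
\prod_j(-iv\,\mu_j)\ \mathrm{ev}_j^*(\gamma_j)\ .
\end{equation}

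\section{Localization}\label{loc}

\subsection{Stable pairs}

\begin{Proposition}\label{locP}
There are signs $\varepsilon_m$, independent of $d$ and $\tau$, for which
$$\ZZ^\R_{P,d}(\tau)=\sum_{2e+m=d}\varepsilon_m\,(-q)^{-m}\,
\ZZ^\circ_P(e,m;\tau\,|\,\Xi)\Big|_{Q=-q^2}\ .$$
\end{Proposition}

The proof is by localization with respect to the unit circle in $\C^*$. We
first identify the fixed loci and then compare orientations.

\subsubsection{Fixed loci}
Let $I$ be a $\C^*$-fixed stable pair on $X$. On $X^\circ$, the cokernel
of the section is finite and invariant, hence zero. So $I|_{X^\circ}$ is
the pull-back of
$$J=[\OO_D\rightarrow\OO_\zeta]\ ,\qquad \zeta\in\Hilb^m(D)\ .$$
The restriction $I|_U$ extends across $D$ as the pull-back of $J$. We
obtain an unexpanded fixed pair $I_Y$ on $Y/D$. Let $\cQ$ be the derived
moduli space of such pairs. Restriction to $U$ and $\overline U$ identifies
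the $\C^*$-fixed locus of pairs on $X$ with
\begin{equation}\label{fp}
\bigsqcup_m\ \cQ\times_{\Hilb^m(D)}\overline{\cQ}\ .
\end{equation}
The derived structures agree, because the invariant part of the
Mayer-Vietoris triangle is
\begin{equation}\label{MV}
\RHom(I,I)^{fix}\rightarrow
\RHom_U(I,I)^{fix}\oplus\RHom_{\overline U}(I,I)^{fix}
\rightarrow\RHom_D(J,J)\ .
\end{equation}

Conjugation exchanges the factors of \eqref{fp}. The real fixed locus is
therefore the preimage of $\Hilb^m_\R$ in $\cQ$. If $I_Y$ has class
$(e,m)$ and Euler characteristic $\chi$, then $I$ has invariants
\begin{equation}\label{nd}
d=2e+m\ ,\qquad n=2\chi-m\ .
\end{equation}

Embed $\cQ$ in a variety $A'$ which is smooth over $\Hilb^m(D)$. Then
$A'\times_{\Hilb^m(D)}\overline{A'}$ provides a chart for \eqref{fp}. Its
real part is the chart of $\cQ$ restricted to the preimage of
$\Hilb^m_\R$. With the orientation induced by $\Hilb^m_\R$, the real fixed
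virtual class pushes forward to
\begin{equation}\label{fix}
[\cQ]^{vir}\cap\Xi
\end{equation}
by Proposition \ref{hilb}.

Let $N(I)=\RHom_Y(I_Y,I_Y)^{mov}[1]$ be the virtual normal bundle of
$\cQ$. The sheaf $\pi_*\OO_{X^\circ}$ is a sum of line bundles, one of
each weight. The nonnegative weights extend across $D$ in one of the
spaces $Y$ and $\overline Y$, and the nonpositive weights extend in the
other. The Mayer-Vietoris triangles of $X$, $Y$, and $\overline Y$
then give
$$\RHom(I,I)^{mov}[1]=N(I)+\overline{N(I)}$$
in equivariant $K$-theory over the real fixed locus. A real equivariant
bundle without fixed part is determined by its complexification. Hence the
real virtual normal bundle is $N(I)$, viewed as a real bundle.

\subsubsection{Local orientation}
The formulas above use a second orientation, which we now define for a
larger class of complexes. A real $\C^*$-equivariant complex
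$I=[\OO_X\rightarrow F]$ is \emph{admissible} if its restriction to
$X^\circ$ is the pull-back of
$$J=[\OO_D\stackrel{r}{\rightarrow}\OO_\zeta]\ ,\qquad
\zeta\in\Hilb^m_\R\ ,\quad r\in\R\ .$$
The sheaf $F$ need not be pure, and the section may vanish.

The orientation of $\Hilb^m_\R$ orients $\RHom_D(J,J)$ for $r=1$, and
hence for all $r$. The real form of the middle term of \eqref{MV} is the
finite-dimensional complex $\RHom_U(I,I)^{fix}$, which has a complex
structure. So \eqref{MV} orients $\RHom(I,I)^{fix}$. We orient the moving
part by the complex structure of $N(I)$. No choice is involved, since a
representation of the circle without fixed part has connected automorphism
group. Let $\omega_{loc}(I)$ be the product orientation. It is continuous
in families of admissible complexes.

\begin{Lemma}\label{sgn}
There are signs $\varepsilon_m$ for which
$$\omega(I)=\varepsilon_m\,(-1)^{(n-m)/2}\,\omega_{loc}(I)$$
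holds for all real $\C^*$-fixed stable pairs.
\end{Lemma}

\begin{proof}
For admissible $I$, define $\varepsilon(I)$ by the same equation, with
$n=\chi(F)$. The sign $\varepsilon(I)$ is locally constant in families.
After scaling the section to zero, we see $\varepsilon(I)$ depends only on
$F$.

Let $E$ be an equivariant sheaf supported on $L$. Replacing $F$ by
$F\oplus E_\R$ adds $B(I,E)^{fix}$ to $\RHom_U(I,I)^{fix}$ and
$B(I,E)^{mov}[1]$ to $N(I)$, in both cases with the given complex
structure. Therefore
$$\omega_{loc}(I\oplus E_\R[-1])=\omega_{loc}(I)\ .$$
Since $n$ increases by $2\chi(E)$, equation \eqref{sum} implies
$\varepsilon(F\oplus E_\R)=\varepsilon(F)$.

Every real sheaf supported on $L\sqcup\oL$ has the form $E_\R$, and every
extension deforms to a split extension. Hence
$\varepsilon(F_1)=\varepsilon(F_2)$ whenever there is a real equivariant
map $F_1\rightarrow F_2$ which is the identity on $X^\circ$.

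The blow-up of $X$ along $L\sqcup\oL$ is a $\PP^1$-bundle over $D$. Let
$F_\zeta$ be the push-forward to $X$ of the structure sheaf of the fibers
over $\zeta$. For a fixed stable pair with support $C$, there are maps
$$F\leftarrow\OO_C\rightarrow F_\zeta$$
which are the identity on $X^\circ$. The second exists because $F_\zeta$
has no sections supported on $L\sqcup\oL$. So
$\varepsilon(F)=\varepsilon(F_\zeta)$. The sheaves $F_\zeta$ form a flat
family over the connected space $\Hilb^m_\R$.
\end{proof}

By Lemma \ref{sgn} and \eqref{nd}, a component of $\cQ$ enters the
localization formula with the factor
$$\varepsilon_m\,(-1)^{\chi-m}\,q^{2\chi-m}
=\varepsilon_m\,(-q)^{-m}(-q^2)^{\chi}\ .$$
Conventions for orienting the preimage in \eqref{fix} only affect
$\varepsilon_m$. The descendents of $\pt_1$ and $\pt_3$ depend only on
$I|_U$, so they agree with the descendents on $\cQ$. Proposition
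\ref{locP} is proven. \qed

\subsection{Stable maps}

\subsubsection{Graph sum}
We recall the localization formula of Georgieva and Zinger
\cite[Section 4]{GZ2}. The real $\T$-fixed loci are indexed by the usual
decorated graphs of \cite{GP} together with an involution covering
$\sigma$. The involution acts freely on the vertices. Only graphs in which
every invariant edge has odd degree contribute.

We state the formula with the vertices over $L$ chosen as representatives
of the conjugate pairs. For our insertions $\tau$, the first point of
every marked pair lies over $L$. Let $\mathsf{V}$ and $\mathsf{E}$ be the
complex vertex and edge terms of \cite{GP}. For an edge of degree $k$
from $\pt_i$ to $\pt_j$,
$$\mathsf{E}_{ij}(k)=\frac{(-1)^k}{k\,(k!)^2}
\Big(\frac{k}{\lambda_i-\lambda_j}\Big)^{2k}
\prod_{l\neq i,j}\ \prod_{r=0}^k
\Big(\frac{(k-r)\lambda_i+r\lambda_j}{k}-\lambda_l\Big)^{-1}.$$
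The weight of a real graph is the inverse of the order of its automorphism
group times the following factors:
\begin{enumerate}
\item[(i)] $(-1)^{g-1+\mathrm{val}}\,\mathsf{V}$ for each vertex over $L$
of genus $g$ with $\mathrm{val}$ incident edges,
\item[(ii)] $-\mathsf{E}_{13}(k)$ for each edge over $L$,
\item[(iii)] $\mathsf{E}_{ij}(k)$ for each conjugate pair of edges joining
$L$ to $\oL$,
\item[(iv)] for each invariant edge from $\pt_1$ to $\pt_2$,
$$\mathsf{E}^\R_{12}(k)=\frac{(-1)^{(k-1)/2}}{k\cdot k!}
\Big(\frac{k}{2a}\Big)^{k}\ \prod_{r=0}^{(k-1)/2}
\Big(\frac{(k-2r)^2a^2}{k^2}-b^2\Big)^{-1}.$$
For an invariant edge from $\pt_3$ to $\pt_4$, exchange $a$ and $b$.
\end{enumerate}

We apply the same weight to a disjoint union $G\sqcup\overline G$ of two
conjugate connected graphs. By homogeneity, conjugation multiplies a vertex
term with descendents $\tau_{k_j}$ by $(-1)^{\mathrm{val}+\sum k_j}$. The
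total valence of $G$ over $\oL$ has the parity of the number of edges
joining $L$ to $\oL$. So the weight of $G\sqcup\overline G$ is
$(-1)^{g(G)-1}$ times the complex weight of $G$ with insertion
$\tau^\sharp$. These graphs produce exactly the second sum in
\eqref{free}. Hence $\ZZ^\R_{GW,d}(\tau)$ is the sum over all real graphs,
connected or not, without components of degree 0.

\subsubsection{Cutting}

\begin{Proposition}\label{locGW}
We have
$$\ZZ^\R_{GW,d}(\tau)=\sum_{2e+m=d}
\ZZ^\circ_{GW}(e,m;\tau\,|\,\Xi)\Big|_{v=-iu}\ .$$
\end{Proposition}

\begin{proof}
Cut every edge joining $L$ to $\oL$, and keep the half of the graph over
$L$. The result is an unexpanded graph for $Y/D$. The real graph is
recovered from an involution of the set of legs which preserves degrees
and covers $\sigma:D\rightarrow D$.

Let $\{i,i'\}=\{1,3\}$, $\{j,j'\}=\{2,4\}$, and $w=\lambda_i-\lambda_j$.
In the relative theory, a leg of degree $k$ over $F_{ij}$ with the class
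$1_{x_{ij}}$ at the relative point has the term
$$\mathsf{f}_{x_{ij}}(k)=\frac{1}{k\cdot k!}\Big(\frac kw\Big)^k
\frac1{\lambda_i-\lambda_{i'}}\
\prod_{r=0}^k\Big(\lambda_i-\lambda_{j'}-\frac{rw}{k}\Big)^{-1}.$$
Comparing the products, we find
$$\mathsf{E}_{ij}(k)=k\,e(T_xD)\,\mathsf{f}_x(k)\,\mathsf{f}_{\sigma x}(k)
\qquad\text{for } x=x_{ij}\ ,$$
and, for odd $k$,
$$\mathsf{E}^\R_{12}(k)=-s\,\mathsf{f}_{x_{12}}(k)\ ,\qquad
\mathsf{E}^\R_{34}(k)=s\,\mathsf{f}_{x_{34}}(k)\ .$$
By \eqref{RG}, a fixed leg receives the class $[R]$, and a pair of
exchanged legs receives $k[\Gamma]$.

Suppose the half graph has arithmetic genus $h$ and $\ell$ legs. The real
genus $g$ satisfies $g-1=2h-2+\ell$. The signs in (i) and (ii) multiply to
$(-1)^{h-1+\ell}$. For $v=-iu$,
$$(-1)^{h-1+\ell}\,u^{g-1}=v^{2h-2}\,(-iv)^{\ell}\ .$$
By \eqref{dict}, the sum over the involutions of the legs is the Wick
expansion of $\Xi$.
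\end{proof}

\section{Capping}\label{cap}

\subsection{Rubber}
The complex correspondence does not hold for the series $\ZZ^\circ$ with
an arbitrary relative condition. We must first cap the four legs.

Consider a rank 2 bundle over $\PP^1$ relative to the fiber over
$\infty$. Let $t_1,t_2$ be the weights of that fiber, and let $-w$ be the
tangent weight of $\PP^1$ at $\infty$. In either theory, the relative
localization formula has the form
$$\ZZ(\eta)=\ZZ^\circ\big(\Rub(t_1,t_2,w)\,\eta\big)\ .$$
The rubber operator $\Rub$ acts on the Fock space of $\C^2$, see
\cite{MOOP}. It preserves the size of partitions and is homogeneous of
degree 0 when $\qq_n(1)$ is given degree $n-1$. Its coefficients have only
powers of $t_1$, $t_2$, and $w$ in the denominators. The operators
$\Rub_P$ and $\Rub_{GW}$ of the two theories are different.

Let $\Rub_D=\bigotimes_x\Rub_x$ act on $\cF$, where $\Rub_x$ is evaluated
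at the weights of $x\in D$.

\begin{Lemma}\label{rub}
In both theories, $\ \Rub_D\,\Xi=\Xi\,$.
\end{Lemma}

\begin{proof}
We treat the three factors of $\Xi$ separately.

At a real fixed point, the weights are $(t,-t)$. For stable pairs, all
rubber integrals beyond the leading term are divisible by $t_1+t_2$, see
\cite{OP,MPT}. So $\Rub_P$ is the identity. For stable maps, Mumford's
relation reduces the Hodge integrand to a monomial in $t$. The remaining
rubber integrals are double Hurwitz numbers \cite{LLZ}. With the
normalization \eqref{dict}, we obtain
$$\Rub_{GW}=\exp\Big(\pm\frac{ivt}{w}\,\mathsf{C}\Big)\ ,$$
where $\mathsf{C}$ is the cut-and-join operator in the variables $p_n$.
The eigenvalue of $\mathsf{C}$ on $\mathsf{s}_\nu$ is the sum of the
contents of $\nu$, which vanishes if $\nu=\nu'$. Hence $\Rub_{GW}$ fixes
\eqref{little}.

For the conjugate points, consider $\C^2\times\PP^1$ relative to both
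ends. In either theory, the partition function and the unexpanded
contribution both equal the inverse of the gluing tensor
\cite{BP,OP,MPT}. In each size, the gluing tensor is a scalar multiple of
$$\Delta=\exp\Big(\sum_{n\geq1}(-1)^{n-1}\frac{t_1t_2}{n}\
\qq_n(1)\otimes\qq_n(1)\Big)\ .$$
Therefore $\Rub(s,s,z)\otimes\Rub(s,s,-z)$ fixes $\Delta$. Let $\theta$ be
the algebra involution $\qq_n(1)\mapsto(-1)^{n-1}\qq_n(1)$. By
homogeneity,
$$\Rub(-s,-s,z)=\theta\ \Rub(s,s,-z)\ \theta\ .$$
So $\Rub_{x_{14}}\otimes\Rub_{x_{32}}$ fixes $(1\otimes\theta)\Delta$,
which is the factor \eqref{cfac}.
\end{proof}

\subsection{Capped localization}
We use two results about the complex theories, equivariant for the full
3-dimensional torus.
\begin{enumerate}
\item[(A)] The capped descendent vertices \cite[Theorem 2]{PP1} and the
capped edges \cite{MOOP,MPT} of the theory of stable pairs are rational
functions of $Q$.
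\item[(B)] The capped descendent vertices \cite{PP2} and the capped edges
\cite{MOOP,MPT} satisfy
\begin{equation}\label{cx}
(-Q)^{-d_\beta/2}\,\ZZ_P(\tau\,|\,\eta)
=(-iv)^{d_\beta-m}\,\ZZ_{GW}(\widehat\tau\,|\,\eta)
\end{equation}
for $(-Q)^{1/2}=e^{iv/2}$. Here $m$ is the total size of the relative
conditions.\footnote{The usual factor $(-iv)^{\ell(\mu)}$ is contained in
\eqref{dict}. Sign conventions for the Nakajima basis differ in the
literature by $\qq_n\mapsto(-1)^{n-1}\qq_n$, which fixes $\Xi$.}
Equation \eqref{cx} is preserved by gluing.
\end{enumerate}

\begin{Proposition}\label{match}
The series $\ZZ^\circ_P(e,m;\tau\,|\,\Xi)$ is rational in $Q$. For
$d=2e+m$, we have
$$q^{-2d}(-q)^{-m}\,\ZZ^\circ_P(e,m;\tau\,|\,\Xi)
=u^{2d}\,\ZZ^\circ_{GW}(e,m;\widehat\tau\,|\,\Xi)$$
after the substitutions $Q=-q^2$, $v=-iu$, and $-q=e^{u/2}$.
\end{Proposition}

\begin{proof}
We first work with the full torus of $Y$. The series
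$\ZZ^\circ(e,m;\tau\,|\,\Rub_D\eta)$ is a localization sum over the toric
graph with vertices $\pt_1,\pt_3$ and edges $L$ and $F_{ij}$. There is a
rubber factor at the outer end of each $F_{ij}$. As in \cite{MOOP}, we
insert a cancelling pair of rubber factors at each of the six half-edges
incident to the vertices. The series is then glued from two capped
descendent vertices and five capped edges. By (A) and (B), it is rational
for stable pairs and satisfies \eqref{cx}.

We now restrict to $\T$, which is a hyperplane in the space of equivariant
parameters. The coefficients of $\ZZ^\circ$ and $\Rub_D$ are regular at
the generic point of the hyperplane in both theories. Write the rational
function with a denominator which is a primitive polynomial in $Q$ over
the local ring of that point. After clearing the denominator, the
expansions at $Q=0$ and $Q=-1$ both specialize. So rationality and
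\eqref{cx} persist.

Finally, let $\eta=\Xi$. The operator $\Rub_D$ disappears by Lemma
\ref{rub}. We have $d_\beta=2d+m$, $(-Q)^{1/2}=-q$, and $-iv=-u$. Equation
\eqref{cx} becomes the claim.
\end{proof}

Theorem \ref{rat} follows from Propositions \ref{locP} and \ref{match}.

\section{Signs}\label{signs}

\subsection{Induction strategy}
By Propositions \ref{locP}, \ref{locGW}, and \ref{match},
\begin{equation}\label{diff}
q^{-2d}\,\ZZ^\R_{P,d}(\tau)-u^{2d}\,\ZZ^\R_{GW,d}(\widehat\tau)
=u^{2d}\sum_{2e+m=d}(\varepsilon_m-1)\,
\ZZ^\circ_{GW}(e,m;\widehat\tau\,|\,\Xi)\ .
\end{equation}
To prove Theorem \ref{cor}, we must show $\varepsilon_m=1$ for all $m$.

The normalization \eqref{norm} gives $\varepsilon_0=1$. For $d=1$ and
$\tau=\tau_0(\pt_1)$, only $F_{12}$ contributes to the leading term of
Proposition \ref{locP}. The insertion is $sz$, the tangent weight of $R$
is $s$, and the normal weight is $z$. The leading term is
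$\varepsilon_1q$, so $\varepsilon_1=1$ by \eqref{norm}.

Let $d\geq2$, and assume $\varepsilon_m=1$ for $m<d$. Write $d=2k+\delta$
with $\delta\in\{0,1\}$, and let
$$\tau=\widehat\tau=\tau_0(\pt_1)^\delta\ .$$

\subsection{Relation}
Since $\delta<d$, the integrals on the left side of \eqref{diff} have
negative degree in $a$ and $b$. The moduli spaces are compact, so the
integrals vanish. We obtain the relation
$$(\varepsilon_d-1)\ \ZZ^\circ_{GW}(0,d;\tau\,|\,\Xi)=0\ .$$
The induction step, and hence Theorem \ref{cor}, follows from the next
result.

\begin{Lemma}
The series $\ZZ^\circ_{GW}(0,d;\tau_0(\pt_1)^\delta\,|\,\Xi)$ is nonzero.
\end{Lemma}

\begin{proof}
Every connected component of the domain has a relative point. A component
of genus $h$ with $\ell$ relative points carries the power
$v^{2h-2+\ell}$. So the coefficient of $v^{-d}$ comes only from $d$
components of genus 0 and degree 1.

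We omit the factors $-iv$ of \eqref{dict}. An unmarked line $F_{ij}$ with
relative class $1_{x_{ij}}$ contributes
$$\frac{1}{(\lambda_i-\lambda_{j'})\,e(T_{x_{ij}}D)}\ .$$
By \eqref{RG}, the term $\qq_1(R)$ contributes
$\frac1{sz}-\frac1{sz}=0$ without an insertion. With the insertion
$\tau_0(\pt_1)$, it contributes $1$. The term
$\frac12\qq_1\qq_1(\Gamma)$ without an insertion contributes
$$\frac{1}{4ab\,s^2}-\frac1{s^2z^2}=\frac1{4ab\,z^2}\ .$$
The number of factors $\qq_1(R)$ has the parity of $d$, and each must
carry an insertion. Up to a power of $i$, the coefficient of $v^{-d}$ is
therefore
$$\frac1{k!}\Big(\frac1{4ab\,z^2}\Big)^{k}\neq0\ .\qedhere$$
\end{proof}

\end{document}
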